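\documentclass{article}
\usepackage{amssymb,amsmath,amsthm}
\newcommand\E{{\mathbb E}}
\newcommand\PP{{\mathbb P}}
\newcommand\R{{\mathbb R}}
\newcommand\N{{\mathbb N}}
\newcommand\Z{{\mathbb Z}}
\newcommand\BB{{\mathbb B}}
\newcommand\cA{{\mathcal A}}
\newcommand\cE{{\mathcal E}}
\newcommand\cF{{\mathcal F}}
\newcommand\cL{{\mathcal L}}
\newcommand\cY{{\mathcal Y}}
\newcommand\cZ{{\mathcal Z}}
\newcommand\ba{{\mathbf a}}
\newcommand\eps{\varepsilon}
\newcommand\LD{{\rm LD}}
\newcommand\dist{{\rm dist}}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}{Proposition}[section]
\newtheorem{Corollary}{Corollary}[section]
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Remark}{Remark}[section]
\numberwithin{equation}{section}

\begin{document}

\title{Large deviations for matrix cocycles over hyperbolic and nonuniformly expanding maps}
\author{Claude}
\date{Autonomous unpublished manuscript}
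\maketitle

\begin{abstract}
We show that every $C^\infty$ linear cocycle over a transitive $C^\infty$ Anosov diffeomorphism satisfies exponential large deviation bounds, for all its Lyapunov exponents and every Gibbs measure. No bunching or irreducibility is assumed. Over nonuniformly expanding maps, H\"older regularity is enough, and the rate is that of Birkhoff sums. We also construct cocycles of any finite smoothness over a horseshoe whose deviation probabilities decay arbitrarily slowly.
\end{abstract}

\noindent{\it MSC2020 subject classifications:} 37H15; 37D20; 37D25; 60F10.\\
\noindent{\it Keywords:} Large deviations, Lyapunov exponents, Anosov diffeomorphisms, Pesin sets, Young towers.

\section{Introduction}

Let $T$ be an ergodic measure preserving transformation of a probability space $(X,\nu)$, and let $A\colon X\to GL_d(\R)$ be measurable, with $A$ and $A^{-1}$ bounded. The products
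\[
A_n(x)=A(T^{n-1}x)\cdots A(Tx)A(x)
\]
are the noncommutative counterpart of Birkhoff sums. By the subadditive ergodic theorem, $n^{-1}\log\|\wedge^jA_n\|$ converges almost surely to the sum $\lambda_1+\dots+\lambda_j$ of the $j$ largest Lyapunov exponents. Our subject is the speed at which
\begin{equation}\label{LD}
\LD_n(\eps)=\nu\Big(\max_{1\le j\le d}\Big|\frac1n\log\|\wedge^jA_n\|-(\lambda_1+\dots+\lambda_j)\Big|\ge\eps\Big),\qquad \eps>0,
\end{equation}
tends to zero when $T$ is chaotic and $A$ is regular.

When $d=1$ the answer is known. For H\"older data the decay is exponential over uniformly hyperbolic maps. For nonuniformly expanding maps whose return times have a stretched exponential moment of order $\gamma$, Cuny, Dedecker and Merlev\`ede \cite{CDM} obtained the optimal bound $Ce^{-cn^\gamma}$.

When $d\ge2$, upward deviations reduce to the scalar case by subadditivity. Downward deviations do not, because one bad alignment between two long blocks can cancel a positive fraction of the growth. For independent matrices, exponential bounds go back to Le Page \cite{LP}. For Gibbs measures on hyperbolic systems, the problem was taken up by Gou\"ezel and Stoyanov \cite{GS}, whose quantitative Pesin theory has the exponential decay of \eqref{LD} as its hypothesis. They verified it when all exponents coincide, when $A$ is locally constant, and when $A$ has continuous invariant holonomies and is either two-dimensional or pinching and twisting. They also treated triangular extensions of such cocycles, and they gave a counterexample which is merely continuous.

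Finer estimates were later obtained for typical fiber-bunched cocycles \cite{DKP,PP}. Schr\"odinger cocycles are treated in \cite{BS,ADZ} for small or locally constant potentials; see also \cite{PWP} for large monotone potentials over the doubling map. Fiber bunching, which is what usually provides the holonomies, asks the cocycle to be nearly conformal. To our knowledge the problem has remained open for general H\"older or smooth cocycles, and even for the derivative of a general smooth Anosov diffeomorphism.

We prove the following three results.
\begin{itemize}
\item If $T$ is a transitive Anosov diffeomorphism, $\nu$ is a Gibbs measure, and $T$ and $A$ are $C^\infty$, then $\LD_n(\eps)$ always decays exponentially (Theorem \ref{smooth}). The same holds on hyperbolic attractors and on surface horseshoes. The exponential returns to Pesin sets of \cite{GS} thus hold unconditionally for these systems.
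\item If $T$ is nonuniformly expanding as in \cite{CDM}, then $\LD_n(\eps)\le Ce^{-cn^\gamma}$ for every H\"older cocycle (Theorem \ref{expanding}).
\item Over the two-sided Bernoulli shift, a H\"older cocycle may have arbitrarily slow deviations (Theorem \ref{example}). On a horseshoe it can be taken $C^r$ for any finite $r$.
\end{itemize}

Our starting point is the method of \cite{CDM}. One writes the system as a function of independent innovations, shows that redrawing distant innovations has little effect, and uses deviation inequalities for martingales with stretched exponential moments. For matrix products, redrawing may a priori change $\log\|A_n\|$ by an amount of order $n$. We show that it is harmless as soon as \emph{one} choice of the distant innovations gives almost maximal growth. To produce this choice we pass to the quotient by a maximal smooth field of slowly growing subspaces along one unstable leaf. The field may degenerate under iteration, but its $C^r$ norm then decays at a rate proportional to $r$, and this can happen only for a fraction $O(1/r)$ of the time.

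Several ideas are borrowed from elsewhere. The quotient by a maximal slow subspace is due to Furstenberg and Kifer \cite{FK} for independent matrices. The stability of growth rates under exponentially small perturbations appears in Ruelle \cite{Ru} and Kalinin \cite{Ka}. The loss in $1/r$ is in the spirit of Yomdin \cite{Yo} and of Buzzi, Crovisier and Sarig \cite{BCS}. Our example builds on the exchange of axes used by Bocker and Viana \cite{BV}.

Section \ref{Sec:coding} contains the coding and an abstract deviation bound. Sections \ref{Sec:smooth} and \ref{Sec:exp} give its applications, and Section \ref{Sec:ex} the example. The proofs are gathered in Section \ref{Sec:proofs}.

\section{Coding and resampling properties}\label{Sec:coding}

Let $X$ be a complete, bounded and separable metric space. A measurable map $T\colon X\to X$ is \emph{nonuniformly expanding} if the following holds. There is a closed set $Y$, with a probability $m$, an at most countable partition $\Gamma$ (mod $0$) into sets of positive measure, and an integrable return time $R\ge1$ which is constant on atoms. The map $F=T^R$ sends each atom bijectively (mod $0$) onto $Y$, with inverse Jacobian $\zeta$. For some $\lambda>1$ and all $x,x'$ in the same atom,
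\begin{gather*}
\dist(Fx,Fx')\ge\lambda\,\dist(x,x'),\\
\max_{0\le k\le R(x)}\dist(T^kx,T^kx')+|\log\zeta(x)-\log\zeta(x')|\le C\,\dist(Fx,Fx').
\end{gather*}
Finally, each cylinder of $F$ has the same $m$-measure as its closure. We denote by $\nu$ the $T$-invariant probability obtained from the absolutely continuous invariant probability of $F$. We assume that
\begin{equation}\label{moment}
\int e^{cR^\gamma}dm<\infty\quad\text{for some $c>0$ and $\gamma\in(0,1]$.}
\end{equation}
The coding on which \cite{CDM} relies is due to Korepanov \cite{Ko} and to Cuny, Dedecker, Korepanov and Merlev\`ede.

\begin{Proposition}[{\cite[Section 2]{CDKM1}, \cite[Section 2.2]{CDKM2}}]\label{coding}
There are a set $\cA$ of finite words over $\Gamma$ and a fully supported probability $P$ on $\cA$ with the following properties. Let $h(a)$ be the sum of the return times along $a\in\cA$, let $\ba=(a_1,a_2,\dots)$ be iid with law $P$, and put $\bar h=\E h(a_1)$. Then
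\begin{equation}\label{hmoment}
\E e^{ch(a_1)^\gamma}<\infty\quad\text{for some }c>0.
\end{equation}
Almost surely, the concatenation $a_1a_2\cdots$ is the $F$-itinerary of a point $\pi(\ba)\in Y$, and
\[
\nu=\bar h^{-1}\,\E\sum_{0\le l<h(a_1)}\delta_{T^l\pi(\ba)}.
\]
\end{Proposition}

We now describe an abstract model which covers both of our applications. It starts from any at most countable set $\cA$ of \emph{letters}, a fully supported probability $P$, and a function $h\ge1$ satisfying \eqref{hmoment}. We write $\PP=P^{\N}$, $\sigma$ for the shift, and $w_n=a_1\cdots a_n$. For a string $w$ of letters, $|w|$ is its length and $h(w)$ is the sum of $h$ over its letters. A sequence of events holds \emph{with overwhelming probability} (w.o.p.) if the complements have probability at most $Ce^{-cn^\gamma}$ for some $C,c>0$.

Let $\cY$ be a compact metric space, with continuous self-maps $y\mapsto ya$, $a\in\cA$. Let $\BB$ be the closed unit ball of a Euclidean space, possibly of dimension zero. One should think of $y$ as a past and of $\BB$ as its unstable leaf. We are given $C^\infty$ maps
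\[
\kappa_{y,a}\colon\BB\to\BB,\qquad M_{y,a}\colon\BB\to GL_d(\R),
\]
which depend continuously on $y$ in the $C^\infty$ topology. They are extended to strings by
\[
\kappa_{y,ww'}=\kappa_{y,w}\circ\kappa_{yw,w'},\qquad
M_{y,ww'}(t)=M_{yw,w'}(t)\,M_{y,w}(\kappa_{yw,w'}(t)).
\]
Thus $M_{y,w}(t)$ is a product with one factor for each letter of $w$. We assume that there are $K>0$ and $\theta\in(0,1)$ such that the following hold.
\begin{itemize}
\item[(H1)] $\|M_{y,a}(t)^{\pm1}\|\le e^{Kh(a)}$, and for each $r\ge1$ there is $C_r$ such that, for all $y$ and $w$,
\[
\|D^r\kappa_{y,w}\|_\infty\le C_r\theta^{|w|},\qquad\|D^rM_{y,w}\|_\infty\le C_re^{Kh(w)}.
\]
\item[(H2)] For $w=a_1\cdots a_n$, the factor of $M_{y,w}(t)$ attached to $a_i$ varies by at most $Ce^{Kh(a_i)}\theta^{\min(i,n-i)}$ as $(y,t)$ ranges over $\cY\times\BB$.
\end{itemize}
By (H1), the sets $\kappa_{y,w_n}(\BB)$ decrease to a point $z(y,\ba)$, which is continuous in $(y,\ba)$. Let $S_y$ be the closure of $\{z(y,\ba):\ba\in\cA^\N\}$.
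\begin{itemize}
\item[(H3)] The maps $y\mapsto z(y,\ba)$, $\ba\in\cA^\N$, are equicontinuous. For all $y$ and $r$, if a $C^r$ function vanishes on $S_y$, then so do its derivatives of order at most $r$.
\end{itemize}

Let $\Phi^+(w)$ and $\Phi^-(w)$ be the supremum and the infimum of $\log\|M_{y,w}(t)\|$ over $\cY\times\BB$. The function $\Phi^+$ is subadditive, so that $L=\lim n^{-1}\E\Phi^+(w_n)$ exists, and $|L|\le K\bar h$. Our resampling estimate is the following.

\begin{Proposition}\label{resampling}
Assume (H1) and (H2). For each $\eps>0$ there is $\delta>0$ such that, w.o.p., $\Phi^+(w_n)\le(L+\eps)n$ and
\[
\Phi^+(w_n)\ge(L-\delta)n\ \Longrightarrow\ \Phi^-(w_n)\ge(L-\eps)n.
\]
Moreover $n^{-1}\Phi^\pm(w_n)\to L$ almost surely.
\end{Proposition}

The main work is to prove that the left-hand side of this implication holds w.o.p.

\begin{Theorem}\label{abstract}
Assume (H1)--(H3). For each $\eps>0$, w.o.p.,
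\[
(L-\eps)n\le\Phi^-(w_n)\le\Phi^+(w_n)\le(L+\eps)n.
\]
\end{Theorem}

\section{Deviation inequalities for smooth cocycles over hyperbolic maps}\label{Sec:smooth}

Let $T$ be a $C^\infty$ diffeomorphism of a compact manifold. Let $X$ be a basic set, that is, a transitive, locally maximal, compact hyperbolic set. A Gibbs measure is the equilibrium state of a H\"older potential on $X$. A $C^\infty$ cocycle is a $C^\infty$ automorphism $A$, covering $T$, of a Euclidean vector bundle of rank $d$ over the manifold. The derivative $A=DT$ is an example.

\begin{Theorem}\label{smooth}
Assume that $X$ is an attractor (for instance, $T$ is a transitive Anosov diffeomorphism and $X$ is the whole manifold), or that the unstable bundle of $X$ has dimension one. Let $\nu$ be a Gibbs measure and $A$ a $C^\infty$ cocycle. For each $\eps>0$ there are $C,c>0$ such that
\[
\LD_n(\eps)\le Ce^{-cn}\qquad\text{for all }n\ge1.
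\]
\end{Theorem}

Let $E_i(x)$ be the Oseledets space of the exponent $\lambda_i$. The Pesin sets are the sublevel sets of
\[
\Pi_\eps(x)=\max_i\ \sup_{v\in E_i(x)\setminus\{0\}}\ \sup_{k,l\in\Z}\ \frac{|A_k(x)v|}{|A_l(x)v|}\,e^{-(k-l)\lambda_i-\eps(|k|+|l|)}.
\]
Consider a H\"older cocycle over a transitive subshift of finite type with a Gibbs measure. The main theorem of \cite{GS} states that if $\LD_n(\eps)$ decays exponentially for every $\eps$, then \eqref{pesin} below holds. Lifting $A$ through a Markov partition, we obtain the following.

\begin{Corollary}
Under the assumptions of Theorem \ref{smooth}, for all $\eps,\delta>0$ there is $C>0$ such that, for all $n\ge1$,
\begin{equation}\label{pesin}
\nu\big(x:\#\{0\le k<n:\Pi_\eps(T^kx)>C\}\ge\delta n\big)\le Ce^{-n/C}.
\end{equation}
\end{Corollary}

\begin{Remark}
The constants come from a compactness argument. We do not claim that they are locally uniform in $A$.
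\end{Remark}

\section{Deviation inequalities for H\"older cocycles over nonuniformly expanding maps}\label{Sec:exp}

\begin{Theorem}\label{expanding}
Let $T$ be nonuniformly expanding and satisfy \eqref{moment}. Let $A\colon X\to GL_d(\R)$ be H\"older, with $A^{-1}$ bounded. For each $\eps>0$ there are $C,c>0$ such that
\[
\LD_n(\eps)\le Ce^{-cn^\gamma}\qquad\text{for all }n\ge1.
\]
\end{Theorem}

\begin{Remark}
The power $n^\gamma$ is optimal already for $d=1$, by \cite[Section 5]{CDM}. For the doubling map, the theorem gives an exponential bound for Schr\"odinger cocycles with any H\"older potential, at every coupling and every energy.
\end{Remark}

A cocycle $A\colon X\to GL_d(\R)$ over a two-sided subshift of finite type is \emph{$\theta$-Lipschitz} if $\|A(x)-A(x')\|\le C\theta^n$ whenever $x_i=x_i'$ for $|i|\le n$. It is \emph{fiber-bunched} if, in addition, $\theta^n\sup_x\|A_n(x)\|\,\|A_n(x)^{-1}\|$ tends to zero exponentially fast. For such cocycles, the pinching and twisting assumptions of \cite{GS} can be dropped in every dimension.

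\begin{Corollary}\label{bunched}
For a fiber-bunched cocycle over a transitive subshift of finite type with a Gibbs measure, $\LD_n(\eps)$ decays exponentially for each $\eps>0$.
\end{Corollary}

\section{An example of a H\"older cocycle with arbitrarily slow deviations}\label{Sec:ex}

Let $T$ be the shift on $X=\{0,1\}^\Z$, and let $\nu$ be the uniform Bernoulli measure.

\begin{Theorem}\label{example}
Let $\theta\in(0,1)$, and let $(u_n)$ be any sequence tending to $0$. There is a $\theta$-Lipschitz cocycle $A\colon X\to SL_2(\R)$ with $\lambda_1>0$ such that
\[
\nu\Big(\log\|A_n\|\le\frac9{10}\lambda_1n\Big)\ge u_n\qquad\text{for infinitely many }n.
\]
\end{Theorem}

\begin{Remark}
Identify $X$ with an affine horseshoe in a surface, and fix $r<\infty$. For small $\theta$ we have $\|A(x)-A(x')\|\le C|x-x'|^{r+1}$ on $X$. By Whitney's theorem, $A$ has a $C^r$ extension near $X$, which we normalize to have determinant one. It extends further to the surface, because $X$ can be covered by disjoint small discs and $SL_2(\R)$ is connected. So in Theorem \ref{smooth}, $C^\infty$ cannot be replaced by any finite smoothness.
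\end{Remark}

\section{Proofs}\label{Sec:proofs}

We use a crude form of the martingale inequality of Fan, Grama and Liu \cite{FGL} which is employed in \cite{CDM}.

\begin{Lemma}\label{mart}
Let $(D_j)$ be adapted to $(\cF_j)$, with $\E(D_j|\cF_{j-1})\le0$ and $\E(e^{c|D_j|^\gamma}|\cF_{j-1})\le C$. For each $\eps>0$, $\max_{l\le n}\sum_{j\le l}D_j\le\eps n$ w.o.p.
\end{Lemma}

\begin{proof}
Put $D_j'=\min(D_j,n)$. W.o.p.\ $D_j'=D_j$ for all $j\le n$. Let $s=bn^{\gamma-1}$ with $0<b\le c/2$, so that $sD_j'\le b|D_j|^\gamma$. From $e^x\le1+x+x^2e^{x^+}$ we get $\E(e^{sD_j'}|\cF_{j-1})\le e^{C's^2}$, where $C'$ depends only on $c,C,\gamma$. Hence
\[
\PP\Big(\sum_{j\le l}D_j'>\eps n\Big)\le e^{-s\eps n+C's^2n}\qquad(l\le n).
\]
Take $b\le\eps/(2C')$ and sum over $l$.
\end{proof}

For each $\delta>0$, the lemma and \eqref{hmoment} give
\begin{equation}\label{heights}
|h(w_n)-n\bar h|\le\delta n\quad\text{and}\quad\max_{i\le n}h(a_i)\le\delta n\qquad\text{w.o.p.}
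\end{equation}

\subsection{Proof of Proposition \ref{resampling}}

Choose $\eta\in(0,1/4)$ with $6K\bar h\eta<\eps/2$. Then choose $\delta\in(0,\eps/8)$ with $(K+5)\delta<\eta\log(1/\theta)$, and an integer $p$ with $\E\Phi^+(w_p)\le(L+\delta/3)p$.

Cut $a_{i+1}\cdots a_j$ into blocks of $p$ letters and a shorter remainder. Apply Lemma \ref{mart} to the values of $\Phi^+$ on the blocks, which are iid, and \eqref{heights} to the remainder. A union bound over $i$ shows that, w.o.p.,
\begin{equation}\label{upper}
\Phi^+(a_{i+1}\cdots a_j)\le L(j-i)+\delta n\qquad\text{for all }0\le i\le j\le n.
\end{equation}
This gives the upper bound. Let $l=\lceil\eta n\rceil$. W.o.p.\ we also have $\max_{i\le n}h(a_i)\le\delta n$, and the sums of $h$ over the first $l$ and over the last $l$ letters are each at most $2\bar hl$. We work on the intersection of these events.

Let $N(y,t)$ be the product of the factors of $M_{y,w_n}(t)$ with indices in $(l,n-l]$. Suppose that $\|M_{y,w_n}(t)\|\ge e^{(L-\delta)n}$ for some $(y,t)$. Applying \eqref{upper} to the two outer parts, we find
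\[
\|N(y,t)\|\ge e^{L(n-2l)-3\delta n}.
\]
For any other $(y',t')$, replace the factors one at a time. By (H2) and \eqref{upper},
\[
\|N(y,t)-N(y',t')\|\le Cn\,\theta^le^{K\delta n}\,e^{L(n-2l-1)+2\delta n}.
\]
By the choice of $\delta$, this is at most $\frac12\|N(y,t)\|$ for large $n$. Restoring the outer factors with (H1) gives, for large $n$,
\[
\log\|M_{y',w_n}(t')\|\ge L(n-2l)-3\delta n-\log2-4K\bar hl\ge(L-\eps)n.
\]
Finally, $n^{-1}\Phi^+(w_n)\to L$ almost surely by Kingman's theorem. The Borel--Cantelli lemma then gives the same limit for $\Phi^-$. \hfill$\square$

\subsection{Proof of Theorem \ref{abstract}}

Fix $\eta\in(0,1)$, and an integer $r\ge1$ such that
\begin{equation}\label{choicer}
\eta r\log(1/\theta)\ge2K\bar h.
\end{equation}
By Proposition \ref{resampling}, it is enough to prove that $\Phi^+(w_n)\ge(L-C_0\eta)n$ w.o.p., with $C_0$ independent of $\eta$. Given $y$ and $\ba$, we write
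\[
y_n=yw_n,\qquad z_n=z(y_n,\sigma^n\ba),\qquad B_n(y,\ba)=M_{y,w_n}(z_n).
\]
Then $\kappa_{y,w_n}(z_n)=z(y,\ba)$ and $B_{n+l}(y,\ba)=B_l(y_n,\sigma^n\ba)B_n(y,\ba)$.

\medskip
\noindent{\bf Step 1. Slow subspaces.} Define
\[
W(y,\ba)=\{v\in\R^d:\limsup n^{-1}\log|B_n(y,\ba)v|<L\}.
\]
Clearly $B_n(y,\ba)W(y,\ba)=W(y_n,\sigma^n\ba)$.

\begin{Lemma}\label{slow}
For almost every $\ba$, the map $y\mapsto W(y,\ba)$ is continuous on $\cY$ and its values are proper subspaces. Moreover, for every $y$ and every $v\notin W=W(y,\ba)$,
\begin{equation}\label{quotient}
\liminf n^{-1}\log\dist(B_nv,B_nW)\ge L.
\end{equation}
\end{Lemma}

\begin{proof}
The exterior powers of $M$ satisfy (H1) and (H2) with $dK$ in place of $K$. By Proposition \ref{resampling}, there are constants $L=L_1\ge\dots\ge L_d$ such that, for almost every $\ba$, the singular values satisfy $n^{-1}\log s_j(B_n(y,\ba))\to L_j$ \emph{uniformly in $y$}. We may also assume that $h(a_n)=o(n)$.

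We use the deterministic multiplicative ergodic theorem \cite[Proposition 1.3]{Ru}. It applies to products $B_n$ whose factors have subexponential norms and for which all the limits $\lim n^{-1}\log\|\wedge^jB_n\|$ exist. It states that $(B_n^{\mathsf T}B_n)^{1/2n}$ converges, and that $|B_nv|^{1/n}$ tends to the largest eigenvalue of the limit in whose eigenspace $v$ has a nonzero component.

Let $p$ be the multiplicity of $L$. If $p=d$, then $W=\{0\}$. Otherwise $W$ is the limit of the spaces $W_n$ spanned by the last $d-p$ right singular vectors of $B_n$. For large $n$ these spaces are continuous in $y$. A unit vector $v\in W_n$ satisfies
\[
\dist(v,W_{n+1})\le\frac{|B_{n+1}v|}{s_p(B_{n+1})}\le e^{Kh(a_{n+1})}\frac{s_{p+1}(B_n)}{s_p(B_{n+1})}.
\]
So the convergence is uniform in $y$, and $W$ is continuous.

The same theorem, applied to $(B_n^{\mathsf T})^{-1}$, gives $n^{-1}\log|(B_n^{\mathsf T})^{-1}u|\to-L$ for $0\ne u\in W^\perp$. Choose such a $u$ with $\langle u,v\rangle\ne0$. Then \eqref{quotient} follows from $\dist(B_nv,B_nW)\ge|\langle u,v\rangle|/|(B_n^{\mathsf T})^{-1}u|$.
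\end{proof}

\noindent{\bf Step 2. Sections.} Consider maps $\psi\colon\BB\to\wedge^j\R^d$, $0\le j\le d$, of class $C^{r-1}$ and with finite norm
\[
\|\psi\|_r=\max_{0\le i<r}\|D^i\psi\|_\infty+{\rm Lip}(D^{r-1}\psi).
\]
Convergence of such maps will always mean $C^{r-1}$ convergence. For this topology the unit ball of $\|\cdot\|_r$ is compact. Put
\[
\cL_{y,w}\psi=(\wedge^jM_{y,w})\,(\psi\circ\kappa_{y,w}).
\]
Let $z\in\kappa_{y,w}(\BB)$, and let $J_z\psi$ be the Taylor polynomial of degree $r-1$ of $\psi$ at $z$. With a new constant $C_r\ge1$, we have
\begin{align}
\|\cL_{y,w}\psi\|_r&\le C_re^{dKh(w)}\|\psi\|_r,\label{crude}\\
\|\cL_{y,w}(\psi-J_z\psi)\|_r&\le C_re^{dKh(w)}\theta^{r|w|}\|\psi\|_r.\label{taylor}
\end{align}
The first bound follows from (H1), the chain rule and the Leibniz rule. For the second, note that $\kappa_{y,w}(\BB)$ lies within $C\theta^{|w|}$ of $z$. On that neighbourhood the $i$th derivative of $\psi-J_z\psi$ is $O(\theta^{(r-i)|w|}\|\psi\|_r)$; for $i=r$, read the Lipschitz constant. In the chain rule this derivative is multiplied by $i$ derivatives of $\kappa_{y,w}$, each of size $O(\theta^{|w|})$. This proves \eqref{taylor}.

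The norm $\|\cL_{y,w}\psi\|_r$ need not be continuous in $(y,\psi)$. However, with $z=\kappa_{y,w}(0)$, the norm $\|\cL_{y,w}J_z\psi\|_r$ is continuous. So \eqref{taylor} gives, on the unit ball,
\begin{equation}\label{usc}
\limsup_{(y',\psi')\to(y,\psi)}\|\cL_{y',w}\psi'\|_r\le\|\cL_{y,w}\psi\|_r+2C_re^{dKh(w)}\theta^{r|w|}.
\end{equation}

We call $\psi$ a \emph{$j$-section} if each of its values is decomposable or zero. A nonzero value represents a $j$-dimensional subspace. We call $\psi$ \emph{slow over $y$} if
\[
\psi(z(y,\ba))\in\wedge^jW(y,\ba)\quad\text{for almost every }\ba.
\]
This condition is closed in $(y,\psi)$ by Lemma \ref{slow}. It implies that $\cL_{y,w}\psi$ is slow over $yw$, since every string has positive probability. Observe also that
\begin{equation}\label{zoom}
\text{if $\psi\not\equiv0$ on $S_y$, then $\cL_{y,w}\psi$ vanishes nowhere for some $w$.}
\end{equation}
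Indeed, $\psi(z(y,\ba))\ne0$ for some $\ba$, and one takes $w=w_n$ with $n$ large.

Let $k$ be the largest integer for which some nowhere vanishing $k$-section is slow over some point of $\cY$. The constant $1$ is a slow $0$-section and $W$ is proper, so $0\le k<d$. By \eqref{zoom}, a $(k+1)$-section which is slow over $y$ vanishes on $S_y$.

\medskip
\noindent{\bf Step 3. Degenerate sections decay fast.} For a $j$-section $\psi$, define the event
\[
\cE(y,\psi)=\begin{cases}
\{\ba:\psi(z(y,\ba))=0\}&\text{if }j=k,\\
\{\ba:\psi(z(y,\ba))\in\wedge^{k+1}W(y,\ba)\}&\text{if }j=k+1.
\end{cases}
\]
In both cases, $\PP(\cE(y,\psi))=1$ forces $\psi$ to vanish on $S_y$. By Lemma \ref{slow} and Fatou's lemma, $\PP(\cE(y,\psi))$ is upper semicontinuous in $(y,\psi)$.

\begin{Lemma}\label{decay}
Fix $y$ and a $j$-section $\psi$, with $j\in\{k,k+1\}$. Put $\psi_n=\cL_{y,w_n}\psi$. Almost surely on $\cE(y,\psi)$,
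\[
\limsup n^{-1}\log\|\psi_n\|_r\le dK\bar h-r\log(1/\theta).
\]
\end{Lemma}

\begin{proof}
We have $\ba\in\cE(y,\psi)$ if and only if $\sigma^n\ba\in\cE(y_n,\psi_n)$. By independence, the conditional probability of $\cE(y,\psi)$ given $w_n$ is the measure of the set $\cE(y_n,\psi_n)$. By L\'evy's zero-one law it tends to $1$ almost surely on $\cE(y,\psi)$. Fix such an $\ba$, with $h(w_n)/n\to\bar h$. We may assume that no $\psi_n$ is identically zero.

Let $(y',\psi',z')$ be any limit point of $(y_n,\psi_n/\|\psi_n\|_r,z_n)$. By semicontinuity $\PP(\cE(y',\psi'))=1$, so $\psi'$ vanishes on $S_{y'}$. The first part of (H3) gives $z'\in S_{y'}$, and the second gives $J_{z'}\psi'=0$. By compactness it follows that
\[
\|J_{z_n}\psi_n\|_r/\|\psi_n\|_r\to0.
\]
Fix $p\ge1$. By \eqref{crude} and \eqref{taylor}, for all large $n$,
\[
\|\psi_{n+p}\|_r\le2C_re^{dKh(a_{n+1}\cdots a_{n+p})}\theta^{rp}\|\psi_n\|_r.
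\]
Iterate this bound along each residue class modulo $p$, and then let $p\to\infty$.
\end{proof}

\noindent{\bf Step 4. An additive functional.} Let $\cZ_0$ be the set of triples $\xi=(y,\phi,\chi)$ such that:
\begin{itemize}
\item $\phi$ is a $k$-section which is slow over $y$, and $\chi$ is a $(k+1)$-section;
\item $\phi$ and $\chi$ vanish nowhere, and $\|\phi\|_r=\|\chi\|_r=1$;
\item at each point of $\BB$, the subspace of $\phi$ is contained in that of $\chi$.
\end{itemize}
This set is nonempty. To see it, take a nowhere vanishing $k$-section $\phi$, slow over some $y$, and a vector $v$ such that $\phi\wedge v\not\equiv0$ on $S_y$. Then apply \eqref{zoom} to $\phi\wedge v$, transport $\phi$ by the same string, and normalize. The closure $\cZ$ of $\cZ_0$ is a compact metric space.

For $\xi\in\cZ_0$, the triples $\xi_n=(y_n,\phi_n/\|\phi_n\|_r,\chi_n/\|\chi_n\|_r)$ remain in $\cZ_0$ and depend only on $\xi$ and $w_n$. With $z=z(y,\ba)$, put
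\begin{align*}
G_n(\xi,\ba)&=\log\frac{|(\wedge^{k+1}B_n)\chi(z)|}{|\chi(z)|}-\log\frac{|(\wedge^kB_n)\phi(z)|}{|\phi(z)|},\\
Q_n(\xi,\ba)&=G_n(\xi,\ba)-\eta\log\|\phi_n\|_r-\eta\log\|\chi_n\|_r.
\end{align*}
Then $Q_{n+l}(\xi,\ba)=Q_n(\xi,\ba)+Q_l(\xi_n,\sigma^n\ba)$. Let $V$ and $V\oplus\R v$ be the subspaces of $\phi(z)$ and $\chi(z)$, where $v\perp V$ is a unit vector. Then $G_n=\log\dist(B_nv,B_nV)$. Together with \eqref{crude}, this gives
\begin{equation}\label{apriori}
-Kh(w_n)\le G_n\le\Phi^+(w_n),\qquad Q_n\ge-(1+2d)Kh(w_n)-2\log C_r.
\end{equation}

For $\xi\in\cZ$ and $q\ge n$, set
\[
Q_{n,q}(\xi,\ba)=\min\big(q,\ \inf Q_n(\xi',\ba')\big).
\]
The infimum is over all $\xi'\in\cZ_0$ with $\dist(\xi',\xi)<1/q$ and all $\ba'$ having the same first $q$ letters as $\ba$. As $q\to\infty$, $Q_{n,q}$ increases to a limit $Q_n^*$. These functions obey the lower bound for $Q_n$ in \eqref{apriori}. We claim that, for every $\xi=(y,\phi,\chi)\in\cZ$,
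\begin{equation}\label{claim}
\liminf n^{-1}Q_n^*(\xi,\ba)\ge L-2\eta dK\bar h\qquad\text{almost surely.}
\end{equation}

Suppose first that $\ba\notin\cE(y,\phi)\cup\cE(y,\chi)$. Then $\phi(z)$ and $\chi(z)$ are nonzero, so $G_n$ extends continuously to $(\xi,\ba)$. Since $\phi$ is slow, we have $V\subset W(y,\ba)$ almost surely, and then $v\notin W(y,\ba)$. By \eqref{quotient}, $\liminf G_n/n\ge L$. Bounding the two norms by \eqref{crude} gives \eqref{claim}.

Suppose next that $\ba\in\cE(y,\psi)$, where $\psi$ is $\phi$ or $\chi$. We use \eqref{apriori} for $G_n$, \eqref{usc} for $\psi$, and \eqref{crude} for the other section. This gives
\[
Q_n^*\ge-Kh(w_n)-\eta\log\big(C_re^{dKh(w_n)}\big)-\eta\log\big(\|\psi_n\|_r+2C_re^{dKh(w_n)}\theta^{rn}\big).
\]
By Lemma \ref{decay}, almost surely on this event,
\[
\liminf n^{-1}Q_n^*\ge-K\bar h-2\eta dK\bar h+\eta r\log(1/\theta).
\]
Now \eqref{claim} follows from \eqref{choicer} and $L\le K\bar h$.

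\medskip
\noindent{\bf Step 5. Conclusion.} Put $\ell=L-2\eta dK\bar h-\eta$, and let $\xi\in\cZ$. By \eqref{claim}, \eqref{apriori} and Fatou's lemma, there is $n$ with $\E Q_n^*(\xi,\cdot)>\ell n$. By monotone convergence, there is $q\ge n$ with $\E Q_{n,q}(\xi,\cdot)>\ell n$. Finitely many of the corresponding balls of radius $1/q$ cover $\cZ$.

We thus obtain an integer $q$ and finitely many pairs $(n_i,f_i)$ with the following properties. We have $1\le n_i\le q$. The function $f_i$ depends only on the first $q$ letters, and satisfies $\E f_i\ge0$ and $|f_i|\le Ch(w_q)$. Each $\xi\in\cZ_0$ has an index $i=i(\xi)$ such that
\[
Q_{n_i}(\xi,\ba)\ge\ell n_i+f_i(\ba)\qquad\text{for all }\ba.
\]

Fix one $\xi=(y,\phi,\chi)\in\cZ_0$, and let $\cF_n$ be the $\sigma$-algebra generated by $w_n$. Define stopping times and increments by
\[
\tau_0=0,\qquad\tau_{j+1}=\tau_j+n_{i(\xi_{\tau_j})},\qquad D_j=f_{i(\xi_{\tau_j})}(\sigma^{\tau_j}\ba).
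\]
The letters after $\tau_j$ are iid and independent of $\cF_{\tau_j}$. Hence $\E(D_j|\cF_{\tau_j})\ge0$, and $\E(e^{c|D_j|^\gamma}|\cF_{\tau_j})\le C$ for some $c>0$. Also, $D_j$ is $\cF_{\tau_{j+q}}$-measurable. So Lemma \ref{mart} applies to $-D_j$ along each residue class modulo $q$. It shows that, w.o.p., $\sum_{j<l}D_j\ge-\eta n$ for all $l\le n$.

Choose $l$ with $\tau_l\le n<\tau_{l+1}$, and bound the last $n-\tau_l<q$ steps by \eqref{apriori} and \eqref{heights}. We get $Q_n(\xi,\ba)\ge(\ell-2\eta)n$ w.o.p. On the other hand, $\phi$ and $\chi$ vanish nowhere, so (H1) gives
\[
\min(\|\phi_n\|_r,\|\chi_n\|_r)\ge c\,e^{-dKh(w_n)}
\]
for some $c>0$. Therefore, w.o.p.,
\[
\Phi^+(w_n)\ge G_n\ge Q_n-2\eta dKh(w_n)-C\ge\big(L-(6dK\bar h+4)\eta\big)n,
\]
which is the required bound. \hfill$\square$

\subsection{Proof of Theorem \ref{smooth}}\label{proofsmooth}

Exterior powers of smooth cocycles are smooth, so it suffices to treat $\log\|A_n\|$. The theorem is trivial when $X$ is a periodic orbit, and we exclude this case. We refer to \cite{Bo} for Markov partitions and Gibbs measures.

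\medskip
\noindent{\bf The model.} Choose a smooth adapted metric and a small $\rho>0$, so that $T^{-1}$ contracts unstable discs of radius $\rho$ by a factor $\theta_0<1$. Take a Markov partition whose rectangles have unstable diameter less than $(1-\theta_0)\rho$. Let $\varpi\colon\Sigma\to X$ be the associated coding map, which is H\"older and finite-to-one. The measure $\nu$ lifts to a Gibbs measure on the transitive subshift $\Sigma$.

Fix a symbol $*$. The one-sided shift is nonuniformly expanding with $\gamma=1$: take $Y=[*]$, the normalized Gibbs measure on $Y$, and the first return time. Let $(\cA,P,h)$ be given by Proposition \ref{coding}. Each letter $a$ is then an admissible word of length $h(a)$ which starts with $*$ and may be followed by $*$.

Let $\cY$ be the compact set of admissible pasts which may be followed by $*$, and let $ya$ denote concatenation. Fix a future $x^*$ starting with $*$, and put $p_y=\varpi(y.x^*)$. Let $\Delta_y$ be the closed disc of radius $\rho$ about $p_y$ in its unstable leaf. Unstable leaves are $C^\infty$ and vary continuously in the $C^\infty$ topology. Their exponential maps therefore give parametrizations $\iota_y\colon\BB\to\Delta_y$ which are continuous in $y$ for that topology.

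The point $T^{-h(w)}p_{yw}=\varpi(y.wx^*)$ lies within $(1-\theta_0)\rho$ of $p_y$ in its leaf. Hence $T^{-h(w)}\Delta_{yw}\subset\Delta_y$. Trivialize the bundle isometrically over a small ball containing all the discs $\Delta_y$, and set
\[
\kappa_{y,w}=\iota_y^{-1}\circ T^{-h(w)}\circ\iota_{yw},\qquad
M_{y,w}=A_{h(w)}\circ T^{-h(w)}\circ\iota_{yw}.
\]

\noindent{\bf The hypotheses.} In exponential charts of the leaves, $T^{-n}$ is a composition $g_n$ of $n$ maps. Their first derivatives are bounded by some $\theta\in[\theta_0,1)$, and their derivatives of each order are uniformly bounded. By induction on $r\ge2$, the chain rule gives
\[
\|D^rg_{n+1}\|_\infty\le\theta\|D^rg_n\|_\infty+C_r'\theta^{2n},
\]
and so $\|D^rg_n\|_\infty\le C_r\theta^n$. Since $h(w)\ge|w|$, this is the bound on $\kappa_{y,w}$ in (H1).

Embed the bundle isometrically in a trivial one, so that $A$ becomes a smooth matrix-valued function. An $r$th derivative of $M_{y,w}$ is a sum of $O(h(w)^r)$ products, in each of which at most $r$ factors are differentiated. It is therefore at most $C_rh(w)^r(1+\|A\|_\infty)^{h(w)}$. This gives (H1), with $K$ independent of $r$.

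The factor attached to $a_i$ is $A_{h(a_i)}(T^{-h(a_i)}p)$, where $p$ lies within $C\theta^{n-i}$ of $\varpi(ya_1\cdots a_i\,.\,a_{i+1}\cdots a_nx^*)$. The latter point moves by at most $C\theta^i$ when $y$ varies, after increasing $\theta<1$ if necessary. For $K$ large, $p\mapsto A_l(T^{-l}p)$ is $Ce^{Kl}$-Lipschitz for all $l$. This proves (H2).

Finally, $z(y,\ba)=\iota_y^{-1}\varpi(y.\ba)$, which is equicontinuous in $y$. The concatenations of letters are dense in $[*]$, because the Gibbs measure has full support. So $\iota_y(S_y)$ is the unstable fibre through $p_y$ of the rectangle $*$. For an attractor, this fibre is the closure of its interior in the leaf. When the leaves are one-dimensional, it has no isolated point. In both cases (H3) follows, by continuity or by Taylor's formula.

\medskip
\noindent{\bf Return to the original time.} Let $(a_0,l)$ be independent of $\ba$, and take each value with $0\le l<h(a_0)$ with probability $P(a_0)/\bar h$. By Proposition \ref{coding}, we can realize a point $x$ of law $\nu$ whose forward itinerary is $a_0a_1a_2\cdots$ with the first $l$ symbols removed. Put $\tau=h(a_0)-l$. Then $T^\tau x=\varpi(y.\ba)$ for some $y\in\cY$. Hence, for every $j$,
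\[
\Phi^-(w_j)\le\log\|A_{h(w_j)}(T^\tau x)\|\le\Phi^+(w_j).
\]
Take $j=\lfloor n/\bar h\rfloor$. Since $A$ and $A^{-1}$ are bounded,
\begin{equation}\label{time}
\big|\log\|A_n(x)\|-\log\|A_{h(w_j)}(T^\tau x)\|\big|\le C\big(\tau+|h(w_j)-n|\big).
\end{equation}
By \eqref{hmoment} and \eqref{heights}, the right-hand side is at most $\eps n/2$ w.o.p. Theorem \ref{abstract} now gives $|n^{-1}\log\|A_n\|-L/\bar h|<\eps$ w.o.p., for every $\eps>0$. In particular $L/\bar h=\lambda_1$, and the theorem follows. \hfill$\square$

\subsection{Proofs of Theorem \ref{expanding} and Corollary \ref{bunched}}

Again it suffices to treat $\log\|A_n\|$. We use Proposition \ref{coding} and put $\hat A(\ba)=A_{h(a_1)}(\pi(\ba))$. By the expansion assumptions and the H\"older property, there are $K$ and $\theta<1$ such that $\|\hat A(\ba)^{\pm1}\|\le e^{Kh(a_1)}$ and
\begin{equation}\label{holder}
\|\hat A(\ba)-\hat A(\ba')\|\le Ce^{Kh(a_1)}\theta^n
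\end{equation}
whenever $\ba$ and $\ba'$ share their first $n\ge1$ letters. We extend $\hat A$ to all of $\cA^\N$ by continuity.

As in \cite{CDM}, we reverse time. Let $\BB$ be a point. A letter $a$ acts on $y\in\cA^\N$ by $y\mapsto(a,y)$, and we set $M_{y,a}=\hat A(a,y)^{\mathsf T}$. Then
\[
A_{h(w_n)}(\pi(\ba))^{\mathsf T}=M_{\sigma^n\ba,\,a_n\cdots a_1}.
\]
To obtain a compact space, represent $y$ by the family $(\hat A(w,y))_w$, indexed by the nonempty strings. These families lie in a countable product of compact subsets of $GL_d(\R)$. Let $\cY$ be their closure. A letter acts by reindexing the family, and $M_{y,a}$ is the transpose of one coordinate, so both extend continuously to $\cY$.

Conditions (H1) and (H3) are immediate, and (H2) follows from \eqref{holder}. The reversed string $a_n\cdots a_1$ has the same law as $w_n$. So Theorem \ref{abstract} and the time change \eqref{time} prove Theorem \ref{expanding}.

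For the corollary we use the usual reduction to a one-sided cocycle. Let $\bar x$ have the same coordinates as $x$ at indices $i\ge0$, and a past which depends only on $x_0$. By fiber bunching, $H(x)=\lim A_n(\bar x)^{-1}A_n(x)$ exists, and the convergence is uniform and exponentially fast. The same is true of the inverses. The Lipschitz constant of the $n$th term grows at most exponentially, so $H$ is H\"older. The H\"older cocycle
\[
H(Tx)A(x)H(x)^{-1}=\lim A_n(\overline{Tx})^{-1}A_{n+1}(\bar x)
\]
depends only on $(x_i)_{i\ge0}$. Theorem \ref{expanding} applies to it with $\gamma=1$, by the inducing scheme of Section \ref{proofsmooth}. A bounded conjugacy changes $\log\|\wedge^jA_n\|$ by a bounded amount, and the corollary follows. \hfill$\square$

\subsection{Proof of Theorem \ref{example}}

We build a bounded cocycle which reproduces, over suitable windows, the products of an unbounded diagonal cocycle with heavy tails.

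\medskip
\noindent{\bf Weights and depths.} Choose integers $20\le g_1<g_2<\cdots$, and put $\ell_k=2^{g_k-k-11}$. We take the $g_k$ so large that $\ell_k\ge g_k$ and $u_{5\ell_k}\le2^{-k-13}$. Define $\varphi(g_k)=\ell_k$, $\varphi(g)=g$ for all other $g\ge20$, and $\varphi(g)=0$ for $g<20$. Then
\begin{equation}\label{mean}
\sum_{g\ge1}2^{-g}\varphi(g)\le10^{-3}.
\end{equation}
We work on the invariant set, dense and of full measure, of sequences $x$ with infinitely many ones in both directions. If $x_i=1$ and the next one is at $i+g$, put $e_i=\varphi(g)$. If $x_i=0$, put $e_i=0$. The \emph{depth} $N_i$ is the largest integer $N\in[0,e_i]$ such that
\begin{equation}\label{sparse}
\sum_{0<|j-i|\le s}e_j\le\frac s{100}\qquad\text{for all }1\le s\le4N.
\end{equation}
We call $i$ a \emph{defect} if $N_i\ge1$, and then put $I_i=[i-2N_i,i+2N_i]$.

Let $i\ne j$ be defects with $N_j\le N_i$ and $I_i\cap I_j\ne\emptyset$. Then $|j-i|\le4N_i$, so \eqref{sparse} gives $N_j\le|j-i|/100$. In particular $N_j<N_i$ and $i\notin I_j$. Again by \eqref{sparse}, for fixed $i$ these intervals $I_j$ together contain at most $5\sum_jN_j\le N_i/5$ integers. We can therefore choose integers
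\[
\alpha_i\in[i-2N_i,i-N_i),\qquad\beta_i\in(i+N_i,i+2N_i]
\]
outside all of them. We take the smallest possible ones. Each such $I_j$ then lies in $(\alpha_i,i)$, in $(i,\beta_i)$, or outside the \emph{window} $[\alpha_i,\beta_i]$. So any two windows are nested or disjoint. Moreover the points $\alpha_i,i,\beta_i$, taken over all defects, are distinct.

\medskip
\noindent{\bf The cocycle.} Let $b=\max(2^{20},\theta^{-22})$. Put $\rho_j=b^{-N_j}$ if $j$ is a defect, and $\rho_j=b$ otherwise. For a defect $i$, let
\[
p_i=\prod_{\alpha_i\le j<i}\rho_j,\qquad q_i=\prod_{i<j\le\beta_i}\rho_j.
\]
By \eqref{sparse}, $p_i$ and $q_i$ are at least $b^{0.98N_i}$. Hence
\begin{equation}\label{tiny}
\rho_i^{-1}p_i^{-2}\le b^{-N_i/2},\qquad\rho_i^{-1}q_i^{-2}\le b^{-N_i/2},\qquad p_i\rho_iq_i\ge1.
\end{equation}
Write
\[
D(\rho)=\begin{pmatrix}\rho&0\\0&1/\rho\end{pmatrix},\qquad
U(t)=\begin{pmatrix}1&t\\0&1\end{pmatrix},\qquad
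J(\rho)=\begin{pmatrix}\rho&-1\\1&0\end{pmatrix}.
\]
For each defect $i$, set
\[
M_{\alpha_i}=D(b)\,U(\rho_i^{-1}p_i^{-2}),\qquad M_i=J(\rho_i),\qquad M_{\beta_i}=U(-\rho_i^{-1}q_i^{-2})^{\mathsf T}D(b).
\]
At every other site, set $M_j=D(b)$. The construction commutes with the shift, so $A(x)=M_0$ satisfies $A(T^jx)=M_j$. Also $\|A\|\le2b$.

We claim that, for each defect $i$,
\begin{equation}\label{window}
M_{\beta_i}\cdots M_{\alpha_i}=D(p_i\rho_iq_i).
\end{equation}
We argue by induction on $N_i$. The inner windows have smaller depth, so the product equals
\[
U(-\rho_i^{-1}q_i^{-2})^{\mathsf T}D(q_i)\,J(\rho_i)\,D(p_i)\,U(\rho_i^{-1}p_i^{-2}).
\]
Now \eqref{window} follows from $J(\rho)=U(1/\rho)^{\mathsf T}D(\rho)U(-1/\rho)$, from the identity $U(t)D(p)=D(p)U(t/p^2)$, and from its transpose.

\medskip
\noindent{\bf Regularity.} Let $r\ge20$. Since $\varphi(g)\ge g$ for $g\ge20$, the number $\min(e_j,r)$ is determined by $x_j,\dots,x_{j+r}$. So $\min(N_j,r)$ is determined by the coordinates within $5r$ of $j$. If $1\le N_i<r$, then $\alpha_i,\beta_i,p_i,q_i$ are determined by the numbers $\min(N_j,r)$ with $|j-i|\le4r$.

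Define $A^{(r)}$ like $A$, except that for defects with $N_i\ge r$ we use $J(0)$ at $i$, and $D(b)$ at $\alpha_i$ and $\beta_i$. Then $A^{(r)}(x)$ depends only on the coordinates in $[-11r,11r]$. By \eqref{tiny},
\[
\|A-A^{(r)}\|\le b^{1-r/2}\le b\,\theta^{11r}.
\]
Hence $A$ extends to a $\theta$-Lipschitz cocycle on $X$.

\medskip
\noindent{\bf The exponent.} By \eqref{mean}, $\E N_0\le\E e_0\le10^{-3}$. The probability that $0$ belongs to some $I_j$ is at most $5\E N_0<1$. By ergodicity, almost surely there are infinitely many positive sites which lie in no window. Between two such sites, \eqref{window} shows that the product of the $M_j$ is $D(\prod\rho_j)$. The ergodic theorem then gives
\[
\lambda_1=\E\log\rho_0\ge(1-2\E N_0)\log b\ge0.99\log b.
\]

\noindent{\bf The deviations.} Let $N=\ell_k$ and $n=5N$. With probability $2^{-g_k-1}$, we have $x_0=1$ and the next one is at $g_k$. Given this event, the weights of the successive ones on each side of $0$ are iid, with mean at most $10^{-3}$. By the maximal ergodic inequality, on each side the probability that the sum of the first $s$ weights exceeds $s/200$ for some $s$ is at most $1/5$. If this happens on neither side, then \eqref{sparse} holds at $i=0$ for all $s$. Therefore
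\[
\nu(N_0=N)\ge2^{-g_k-2}.
\]
The events $\{N_i=N\}$, $2N\le i<3N$, are disjoint, because defects of equal depth have disjoint intervals $I_i$. So their union has probability at least $N2^{-g_k-2}=2^{-k-13}\ge u_n$.

On this union, $[0,n)$ contains a window of depth $N$. If $s$ is its length, then by \eqref{window} and \eqref{tiny} the product over it has norm $p_i\rho_iq_i\le b^{s-N}$. Consequently
\[
\|A_n\|\le(2b)^nb^{-N}=(2b^{4/5})^n\le b^{0.85n}\le e^{0.9\lambda_1n}.
\]
This holds with probability at least $u_n$ for every $n=5\ell_k$, which proves the theorem. \hfill$\square$

\end{document}
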